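\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}
\usepackage[utf8]{inputenc}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\m}{\mathfrak{m}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}

\begin{document}

\title[The smallest height in a Galois extension]{The smallest height in a Galois extension of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Amoroso and Masser proved that a non-torsion element of a Galois extension of $\Q$ of degree $D$ has Weil height at least $C(\varepsilon)D^{-1/2-\varepsilon}$. We determine the exact minimum. If $D$ is large enough, the least positive height occurring in a Galois extension of degree at most $D$ is $(\log 2)/(2W)$, where $W$ is the largest multiple of $8$ with $W\varphi(W)\leq 2D$, and we list the numbers attaining it. This minimum is asymptotic to $(\log 2)/\sqrt{8e^\gamma D\log\log D}$. We solve the same problem for algebraic integers. We then show that the product of the heights of $n$ multiplicatively independent elements is at least $C(n)(D\log\log 16D)^{-n/(n+1)}$, which is optimal up to the constant. Finally, we describe the degrees in which polynomially small heights occur.
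\end{abstract}

\maketitle

\section{Introduction}
We write $h$ for the absolute logarithmic Weil height on $\bar{\Q}^\times$, $\varphi$ for Euler's function and $\gamma$ for Euler's constant. A \textit{Galois field} will mean a finite Galois extension of $\Q$. An algebraic number is \textit{non-torsion} if it is neither $0$ nor a root of unity. By Kronecker's theorem, the non-torsion numbers are those of positive height.

Lehmer's problem asks whether a non-torsion number of degree $d$ has height at least $C/d$ for an absolute constant $C>0$. Dobrowolski proved this up to a power of $\log d$ \cite{D79}. Much better bounds hold for elements of Galois fields, and the question there is to find the true size of the smallest height. We consider three forms of this question:
\begin{enumerate}
\item one number in a Galois field of degree at most $D$;
\item several multiplicatively independent numbers in such a field;
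\item one number in a Galois field whose exact degree or ramification is known.
\end{enumerate}
Each of the following subsections recalls what is known about one of them and states our result.

\subsection{The smallest height}
For abelian fields the degree plays no role. Amoroso and Dvornicich obtained the lower bound $(\log 5)/12$ \cite{AD00}, and Okazaki recently showed that the optimal constant is $(\log 7)/12$ \cite{O26}. For arbitrary Galois fields, Amoroso and David proved that Lehmer's bound holds \cite{AD99}. To our knowledge, the best general estimate is the following one.

\begin{thm}[Amoroso--Masser, \cite{AM16}] \label{thm AM}
For every $\varepsilon>0$, there is $C(\varepsilon)>0$ such that each non-torsion element $\alpha$ of a Galois field of degree $D$ satisfies
\[ h(\alpha)\geq C(\varepsilon)D^{-1/2-\varepsilon}. \]
\end{thm}

The splitting field of $X^w-2$ shows that $1/2$ cannot be lowered. This leaves open the order of magnitude of the minimum, and a fortiori its value.

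Let $\m(D)$ be the least height of a non-torsion number lying in some Galois field of degree at most $D$. Let $\m^{int}(D)$ be the same quantity for algebraic integers. Both minima exist by Northcott's theorem. For a positive integer $q$ and large $D$, put
\[ W_q(D)=\max\{w\geq 1 \; : \; q\mid w \; \text{ and } \; w\varphi(w)\leq 2D\}. \]
We write $\theta=(1+\sqrt5)/2$. Our main result computes both minima.

\begin{thm} \label{thm exact}
The following statements hold for all sufficiently large $D$.
\begin{enumerate}
\item Put $W=W_8(D)$. Then
\[ \m(D)=\frac{\log 2}{2W}. \]
The numbers attaining this minimum are precisely the roots of the four polynomials $2X^{2W}+tX^W+2$ with $t\in\{\pm1,\pm3\}$.
\item Put $W=W_1(D)$. Then $\m^{int}(D)=(\log\theta)/W$, and this minimum is attained by $\theta^{2/W}$.
\end{enumerate}
In particular, as $D\to+\infty$,
\[ \m(D)\sim\frac{\log 2}{\sqrt{8e^\gamma D\log\log D}} \quad\text{and}\quad \m^{int}(D)\sim\frac{\log \theta}{\sqrt{2e^\gamma D\log\log D}}. \]
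\end{thm}

\begin{rk}
Every estimate in the proof is effective, so the formulas hold beyond a computable threshold. We have not computed it, and we make no claim about small values of $D$.
\end{rk}

\subsection{Multiplicatively independent numbers}
Let $\alpha_1,\dots,\alpha_n$ be multiplicatively independent elements of a number field of degree $D$. Amoroso and David conjectured that the product of their heights is at least $C(n)/D$, and they proved it up to a power of $\log D$ \cite{AD99}. Amoroso and Viada later improved this power \cite{AV12}. In a Galois extension the right exponent is $n/(n+1)$ rather than $1$, and we obtain the optimal secondary factor as well.

\begin{thm} \label{thm product}
Let $L/K$ be a Galois extension of number fields, and put $D=[L:\Q]$. If $\alpha_1,\dots,\alpha_n\in L^\times$ are multiplicatively independent, then
\begin{equation} \label{eq product}
h(\alpha_1)\cdots h(\alpha_n)\geq C\,(D\log\log 16D)^{-n/(n+1)},
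\end{equation}
where $C>0$ depends only on $n$ and $[K:\Q]$.

Conversely, there is $C'(n)>0$ with the following property. For every large $D$, some Galois field of degree at most $D$ contains $n$ multiplicatively independent elements whose heights have product at most $C'(n)(D\log\log 16D)^{-n/(n+1)}$.
\end{thm}

\subsection{Prescribed degree or ramification}
Amoroso and Masser also proved that a non-torsion \textit{generator} of a Galois field of degree $D$ has height at least $C(\varepsilon)D^{-\varepsilon}$ \cite{AM16}. We show that, for most degrees, such a bound holds for all non-torsion elements of the field. The obstruction is measured by
\[ \rho(D)=\max\{m\geq 1 \; : \; m\varphi(m) \text{ divides } D\}. \]

\begin{thm} \label{thm degree}
Let $L/K$ be a Galois extension of number fields, put $D=[L:\Q]$, and let $\varepsilon>0$. There is $C>0$, depending only on $\varepsilon$ and $[K:\Q]$, such that every non-torsion $\alpha\in L$ has the following properties.
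\begin{enumerate}
\item We have $h(\alpha)\geq C\min\{\rho(D)^{-1},D^{-\varepsilon}\}$.
\item Let $v$ be a place of $L$ above a prime $p$, with ramification index $e_v$ over $\Q$. If $\alpha$ is not a unit at $v$, then $h(\alpha)\geq C\min\{(\log p)/e_v, D^{-\varepsilon}\}$.
\end{enumerate}
Conversely, for every $D\geq 1$, some Galois field of degree exactly $D$ contains an element of height $(\log 2)/\rho(D)$.
\end{thm}

\begin{cor} \label{cor degree}
Fix $0<\varepsilon<1/2$. Let $N(X)$ count the integers $D\leq X$ such that some Galois field of degree $D$ contains a non-torsion element of height at most $D^{-\varepsilon}$. Then, for large $X$,
\[ X^{1-\varepsilon}/\log X\ll_\varepsilon N(X)\ll_\varepsilon X^{1-\varepsilon}. \]
\end{cor}

\begin{rk}
Theorem \ref{thm degree} only describes the heights below a fixed negative power of $D$. It does not decide whether the non-torsion generators of Galois fields have height bounded below by an absolute constant.
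\end{rk}

\section{Preliminaries}
This section collects the results that we quote, and proves an estimate on Euler's function. We write $\mu_w$ for the group of $w$-th roots of unity and $\mu(F)$ for the group of roots of unity of a number field $F$. The inequality $\varphi(w)\geq\sqrt{w/2}$ gives
\begin{equation} \label{eq roots}
\#\mu(F)\leq 2[F:\Q]^2.
\end{equation}

\subsection{Heights} \label{ss heights}
The following facts can be found in \cite[Chapter 1]{BG06}. The height is Galois invariant and is unchanged under multiplication by a root of unity. It satisfies $h(xy)\leq h(x)+h(y)$ and $h(x^a)=\vert a\vert h(x)$ for $a\in\Z$. If $x$ has degree $d$, then $e^{dh(x)}$ is the Mahler measure of its minimal polynomial over $\Z$. By Northcott's theorem, the non-torsion numbers of degree at most $d$ have a least height, which we call $\eta(d)$.

We need three deeper bounds.

\begin{thm}[Amoroso--David, \cite{AD99}] \label{thm ADavid}
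For every $r\geq1$, there are positive constants $c(r)$ and $\kappa(r)$ such that any multiplicatively independent elements $x_1,\dots,x_r$ of a number field of degree $D$ satisfy
\[ h(x_1)\cdots h(x_r)\geq c(r)D^{-1}(\log 3D)^{-\kappa(r)}. \]
\end{thm}

\begin{thm} \label{thm abelian}
Let $\beta$ be a non-torsion element of an abelian extension of $\Q$.
\begin{enumerate}
\item \textup{(Amoroso--Dvornicich, \cite{AD00})} We have $h(\beta)\geq(\log 5)/12$.
\item \textup{(Schinzel, \cite{S73})} If $\beta$ is an algebraic integer, then $h(\beta)\geq(\log\theta)/2$.
\end{enumerate}
\end{thm}

\subsection{Euler's function}
The theorems of Landau and Mertens \cite[Theorems 328 and 429]{HW} give, as $Y\to+\infty$,
\begin{equation} \label{eq Landau}
\max_{w\leq Y}\frac{w}{\varphi(w)}\leq(e^\gamma+o(1))\log\log Y \quad\text{and}\quad \prod_{p\leq Y}\Big(1-\frac1p\Big)^{-1}\sim e^\gamma\log Y.
\end{equation}
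Let $F$ be a number field of degree at most $D$ and put $w=\#\mu(F)$. By \eqref{eq roots} and \eqref{eq Landau}, we have, uniformly in $F$,
\begin{equation} \label{eq w}
\frac{w}{\varphi(w)}\leq(e^\gamma+o(1))\log\log D \quad\text{as } D\to+\infty.
\end{equation}
In particular, $w/\varphi(w)\ll\log\log 16D$ for all $D\geq1$.

\begin{lmm} \label{lmm totient}
Fix positive integers $n$ and $q$. For large $X$, let $w(X)$ be the largest multiple $w$ of $q$ such that $w^n\varphi(w)\leq X$. Then
\[ w(X)^{n+1}\sim e^\gamma X\log\log X. \]
Moreover, each fixed prime divides $w(X)$ once $X$ is large enough.
\end{lmm}

\begin{proof}
Put $w=w(X)$. We have $w\leq X$ and $w^{n+1}\leq Xw/\varphi(w)$, so the upper bound follows from \eqref{eq Landau}.

For the lower bound, put $Y=\log X/\log\log X$ and $Q=q\prod_{p\leq Y}p$. Chebyshev's estimate gives $Q=X^{o(1)}$, and \eqref{eq Landau} gives $Q/\varphi(Q)\sim e^\gamma\log\log X$. Let $w'$ be the largest multiple of $Q$ not exceeding $(XQ/\varphi(Q))^{1/(n+1)}$. Since $Q$ divides $w'$, we have $\varphi(w')/w'\leq\varphi(Q)/Q$, and therefore $(w')^n\varphi(w')\leq X$. Thus $w\geq w'$. As $Q=X^{o(1)}$, we also have $(w')^{n+1}\sim e^\gamma X\log\log X$.

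Finally, fix a prime $p$. If $p$ does not divide $w$, then
\[ w^{n+1}\leq X\Big(1-\frac1p\Big)\frac{pw}{\varphi(pw)}\leq\Big(1-\frac1p+o(1)\Big)e^\gamma X\log\log X. \]
For large $X$, this contradicts the first assertion.
\end{proof}

Taking $n=1$ and $X=2D$, we obtain for each fixed $q$
\begin{equation} \label{eq W}
W_q(D)^2\sim 2e^\gamma D\log\log D.
\end{equation}

\section{Proofs of Theorems \ref{thm product} and \ref{thm degree}}
We first show that the elements of small height in a Galois extension are radicals over one subfield of bounded degree. This step follows the argument of Amoroso and Masser \cite{AM16}, who distinguish cases according to the multiplicative rank of the conjugates.

The second subsection gives two lower bounds for such radicals. One of them decreases with the number of roots of unity in the field, the other essentially increases with it, and neither has a logarithmic loss. The theorems are deduced in the last two subsections. Theorem \ref{thm ADavid} is only applied with a power of $D$ to spare, so its logarithmic factor does not appear in our results.

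\subsection{Small numbers are radicals}

\begin{prop} \label{prop radical}
Let $\varepsilon>0$ and $d_0\geq1$. There are $c>0$ and $d\geq1$, depending only on $\varepsilon$ and $d_0$, with the following property. Let $L/K$ be a Galois extension of number fields with $[K:\Q]\leq d_0$. Put $D=[L:\Q]$ and $w=\#\mu(L)$. Then $L$ has a subfield $k$ of degree at most $d$ over $\Q$ such that $x^w\in k$ for all $x\in L^\times$ with $h(x)<cD^{-\varepsilon}$.
\end{prop}

\begin{proof}
Fix an integer $r>1/\varepsilon$. Since $r\varepsilon>1$, we can choose $c>0$ so that
\[ c^rD^{-r\varepsilon}\leq c(r)D^{-1}(\log3D)^{-\kappa(r)} \quad\text{for all } D\geq1. \]
Let $\Sigma$ be the set of $x\in L^\times$ with $h(x)<cD^{-\varepsilon}$. Let $V$ be the span of its image in the $\Q$-vector space $L^\times\otimes_\Z\Q$. By Theorem \ref{thm ADavid}, the set $\Sigma$ does not contain $r$ multiplicatively independent elements. Hence $\dim V<r$.

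The group $\Gal(L/K)$ preserves $\Sigma$, so it acts on $V$. Let $H$ be the kernel of this action and put $k=L^H$. A finite subgroup of $\GL(V)$ preserves a lattice, and by Minkowski's lemma it acts faithfully on this lattice modulo $3$. Its order is therefore at most $3^{r^2}$. Consequently, $[k:\Q]\leq d:=3^{r^2}d_0$.

Let $x\in\Sigma$ and $\sigma\in H$. The elements $\sigma(x)$ and $x$ have the same image in $V$, so $\sigma(x)/x\in\mu(L)$. Thus $\sigma$ fixes $x^w$, which proves that $x^w\in k$.
\end{proof}

\subsection{Heights of radicals}
In this subsection, $k$ is a number field of degree at most $d$, $w$ is a positive integer and $M=k(\mu_w)$. We put $\delta=\eta(d)/(2d^2)$.

The cocycle computation in the next lemma is classical. It is a case of Sah's lemma, and is closely related to Schinzel's theorem on abelian binomials \cite{S77}.

\begin{lmm} \label{lmm cyclotomic}
Let $x\in M$ be non-torsion and assume that $x^w\in k$. Then $h(x)\geq\delta$.
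\end{lmm}

\begin{proof}
The group $A=\Gal(M/k)$ is abelian. For $\sigma\in A$, put $c_\sigma=\sigma(x)/x\in\mu_w$, and choose $a_\sigma\in\Z$ such that $\sigma(\zeta)=\zeta^{a_\sigma}$ for all $\zeta\in\mu_w$. We have $c_{\sigma\tau}=c_\sigma c_\tau^{a_\sigma}$. The equality $\sigma\tau=\tau\sigma$ therefore gives
\[ c_\sigma^{a_\tau-1}=c_\tau^{a_\sigma-1} \quad\text{for all } \sigma,\tau\in A. \]
This says that every $\sigma\in A$ fixes $x^{a_\tau-1}/c_\tau$.

Hence the group $\{i\in\Z : x^i\in k^\times\mu_w\}$ contains $w$ and all the integers $a_\tau-1$. It thus contains their greatest common divisor $u$. The group $\mu_u$ is contained in $M$ and is fixed by $A$, so $\mu_u\subset k$ and $u\leq2d^2$ by \eqref{eq roots}. Now $x^u$ is the product of a root of unity and a non-torsion element of $k$. We conclude that $h(x)=h(x^u)/u\geq\delta$.
\end{proof}

For $a=(a_1,\dots,a_j)\in\Z^j$, we abbreviate $\alpha_1^{a_1}\cdots\alpha_j^{a_j}$ to $\alpha^a$.

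\begin{lmm} \label{lmm Kummer}
Let $\alpha_1,\dots,\alpha_j\in\bar{\Q}^\times$ satisfy $\alpha_i^w\in M$ for all $i$, and put $M'=M(\alpha_1,\dots,\alpha_j)$. Then the group $\Lambda=\{a\in\Z^j : \alpha^a\in M\}$ has index $[M':M]$ in $\Z^j$. In particular, if $j=1$, then $m=[M':M]$ divides $w$ and $\alpha_1^m\in M$.
\end{lmm}

\begin{proof}
As $\mu_w\subset M$, the extension $M'/M$ is Galois and the map
\[ \Gal(M'/M)\times\Z^j\to\mu_w,\qquad(\sigma,a)\mapsto\sigma(\alpha^a)/\alpha^a \]
is bilinear. Its left kernel is trivial and its right kernel is $\Lambda$. The finite groups $\Gal(M'/M)$ and $\Z^j/\Lambda$ are thus dual to each other. When $j=1$, we get $\Lambda=m\Z$, and $w\in\Lambda$.
\end{proof}

\begin{prop} \label{prop two bounds}
Let $\alpha_1,\dots,\alpha_j$ be multiplicatively independent algebraic numbers with $\alpha_i^w\in k$ for all $i$. Put $P=h(\alpha_1)\cdots h(\alpha_j)$ and $N=[M(\alpha_1,\dots,\alpha_j):M]$. Then
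\[ P\geq\Big(\frac{\eta(d)}{w}\Big)^j \quad\text{and}\quad P\geq\frac{\delta^j}{j!\,N}. \]
\end{prop}

\begin{proof}
The first bound follows from $wh(\alpha_i)=h(\alpha_i^w)\geq\eta(d)$.

Let $\Lambda$ be the lattice of Lemma \ref{lmm Kummer}, which has covolume $N$. If $a\in\Lambda$ is non-zero, then Lemma \ref{lmm cyclotomic} applies to $\alpha^a$ and gives
\[ \sum_{i=1}^j\vert a_i\vert h(\alpha_i)\geq h(\alpha^a)\geq\delta. \]
Thus the symmetric convex set $\{a\in\R^j : \sum_i\vert a_i\vert h(\alpha_i)<\delta\}$ contains no non-zero point of $\Lambda$. Its volume is $(2\delta)^j/(j!\,P)$, and Minkowski's convex body theorem bounds this volume by $2^jN$. This is the second bound.
\end{proof}

\subsection{Proof of Theorem \ref{thm product}}
Implied constants depend only on $n$ and $[K:\Q]$. Put $\Delta=D\log\log16D$, so that $\Delta\geq D$. Apply Proposition \ref{prop radical} with $\varepsilon=1/(n^2(n+1))$, and keep its notation. After renumbering, there is $j\in\{0,\dots,n\}$ such that $h(\alpha_i)<cD^{-\varepsilon}$ exactly when $i\leq j$. Put $P=h(\alpha_1)\cdots h(\alpha_j)$. We claim that
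\begin{equation} \label{eq P}
P\gg\Delta^{-j/(j+1)}.
\end{equation}

This is trivial if $j=0$, so assume $j\geq1$. We have $\alpha_i^w\in k$ for $i\leq j$. The field $M=k(\mu_w)$ is contained in $L$ and has degree at least $\varphi(w)$. Hence $[M(\alpha_1,\dots,\alpha_j):M]\leq D/\varphi(w)$, and Proposition \ref{prop two bounds} gives
\[ P\gg w^{-j} \quad\text{and}\quad P\gg\varphi(w)/D. \]
Multiplying the first inequality by the $j$-th power of the second, and using \eqref{eq w}, we get
\[ P^{j+1}\gg\Big(\frac{\varphi(w)}{wD}\Big)^j\gg\Delta^{-j}. \]
This proves \eqref{eq P}.

If $j=n$, then \eqref{eq P} is \eqref{eq product}. If $j<n$, then
\[ \frac{j}{j+1}+(n-j)\varepsilon\leq\frac{n-1}{n}+\frac{1}{n(n+1)}=\frac{n}{n+1}, \]
and therefore
\[ h(\alpha_1)\cdots h(\alpha_n)\gg\Delta^{-j/(j+1)}D^{-(n-j)\varepsilon}\geq\Delta^{-n/(n+1)}. \]

For the converse, let $w$ be the largest integer with $w^n\varphi(w)\leq D$, and let $p_1,\dots,p_n$ be the first $n$ primes. The Galois field $\Q(\mu_w,p_1^{1/w},\dots,p_n^{1/w})$ has degree at most $D$. The numbers $p_i^{1/w}$ are multiplicatively independent, and the product of their heights is $w^{-n}\prod_i\log p_i$. By Lemma \ref{lmm totient}, this is $\ll\Delta^{-n/(n+1)}$. \qed

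\subsection{Proofs of Theorem \ref{thm degree} and Corollary \ref{cor degree}}

\begin{proof}[Proof of Theorem \ref{thm degree}]
We keep the notation of Proposition \ref{prop radical}. For both assertions we may assume that $h(\alpha)<cD^{-\varepsilon}$, so that $\alpha^w\in k$.

(1) Put $M=k(\mu_w)$ and $m=[M(\alpha):M]$. By Lemma \ref{lmm Kummer}, $m$ divides $w$. Thus $\varphi(m)$ divides $[M:\Q]$, and $m\varphi(m)$ divides $[M(\alpha):\Q]$, which divides $D$. Hence $m\leq\rho(D)$. Proposition \ref{prop two bounds} gives $h(\alpha)\geq\delta/m\geq\delta/\rho(D)$.

(2) Normalize $\vert\cdot\vert_v$ by $\vert p\vert_v=1/p$. Replacing $\alpha$ with its inverse if necessary, we may assume that $\vert\alpha\vert_v>1$. The value group of $L$ at $v$ is $p^{\Z/e_v}$, so $\log\vert\alpha\vert_v\geq(\log p)/e_v$. We compute the height of $\alpha^w$ in the field $k$ and keep only the place below $v$. This gives
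\[ wh(\alpha)=h(\alpha^w)\geq\frac{\log\vert\alpha^w\vert_v}{[k:\Q]}\geq\frac{w\log p}{d\,e_v}. \]

For the converse, put $m=\rho(D)$. The degree $D_1$ of the Galois field $F=\Q(\mu_m,2^{1/m})$ divides $m\varphi(m)$ by Lemma \ref{lmm Kummer}, and so it divides $D$. Choose a prime $\ell\equiv1\pmod D$ which is unramified in $F$. Let $F'$ be the subfield of $\Q(\mu_\ell)$ of degree $D/D_1$. Since $\ell$ is totally ramified in $F'$, we have $F\cap F'=\Q$. Thus $FF'$ is a Galois field of degree $D$ containing $2^{1/m}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor degree}]
Apply Theorem \ref{thm degree}(1) with $\varepsilon/2$ in place of $\varepsilon$. It shows that every large integer $D$ counted by $N$ satisfies $\rho(D)\geq CD^\varepsilon$.

The identity $m/\varphi(m)=\sum_s1/\varphi(s)$, where $s$ runs over the squarefree divisors of $m$, gives $\sum_{m\leq z}m/\varphi(m)\ll z$. By partial summation, $\sum_{m\geq z}1/(m\varphi(m))\ll1/z$. For large $Y$, we deduce that
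\[ N(2Y)-N(Y)\leq\sum_{m\geq CY^\varepsilon}\frac{2Y}{m\varphi(m)}\ll_\varepsilon Y^{1-\varepsilon}. \]
Summing over dyadic intervals proves the upper bound.

Now let $p\in[X^\varepsilon,2X^\varepsilon]$ be a prime, and let $D\leq X$ be a multiple of $p(p-1)$. Then $\rho(D)\geq p\geq D^\varepsilon$, so $D$ is counted by $N(X)$ according to the last part of Theorem \ref{thm degree}. There are $\gg_\varepsilon X^\varepsilon/\log X$ such primes, and each of them gives $\gg X^{1-2\varepsilon}$ values of $D$. An integer $D\leq X$ arises from at most $1/\varepsilon$ of these primes. The lower bound follows.
\end{proof}

\section{Proof of Theorem \ref{thm exact}}
We first construct the extremal numbers. Theorem \ref{thm product} then shows that any competitor is a radical of a rational or quadratic number. In the last subsection, we identify this number with the help of Theorem \ref{thm abelian}. The asymptotic formulas of Theorem \ref{thm exact} follow from the exact ones and \eqref{eq W}.

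\subsection{The extremal numbers}

\begin{lmm} \label{lmm examples}
Let $D$ be large enough.
\begin{enumerate}
\item Put $W=W_8(D)$ and let $t\in\{\pm1,\pm3\}$. Every root of $2X^{2W}+tX^W+2$ has height $(\log2)/(2W)$ and lies in a Galois field of degree at most $D$.
\item Put $W=W_1(D)$. The algebraic integer $\theta^{2/W}$ has height $(\log\theta)/W$ and lies in a Galois field of degree at most $D$.
\end{enumerate}
\end{lmm}

\begin{proof}
(1) Let $\alpha$ be a root, and put $b=\alpha^W$ and $\beta=\alpha^{W/2}$. The polynomial $2X^2+tX+2$ is primitive, and its roots $b,b^{-1}$ are non-real of modulus $1$. Hence $h(b)=(\log2)/2$, which gives the height of $\alpha$. Moreover,
\begin{equation} \label{eq beta}
(\beta+\beta^{-1})^2=\frac{4-t}{2} \quad\text{and}\quad (\beta-\beta^{-1})^2=-\frac{4+t}{2}.
\end{equation}
By Lemma \ref{lmm totient}, $W$ is divisible by $8\cdot3\cdot5\cdot7$. The field $\Q(\mu_W)$ therefore contains the square roots of $-1,2,3,5$ and $7$. By \eqref{eq beta}, it contains $\beta$.

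The roots of $2X^{2W}+tX^W+2$ are the numbers $\zeta\alpha^{\pm1}$ with $\zeta\in\mu_W$, so its splitting field is $\Q(\mu_W,\alpha)$. Since $\alpha^{W/2}\in\Q(\mu_W)$, this field has degree at most $W\varphi(W)/2\leq D$.

(2) The value of the height comes from $h(\theta)=(\log\theta)/2$. By Lemma \ref{lmm totient}, $W$ is divisible by $10$, and so $\theta\in\Q(\mu_W)$. The splitting field of $X^{2W}-3X^W+1$ is $\Q(\mu_W,\theta^{2/W})$. Its degree is again at most $W\varphi(W)/2\leq D$.
\end{proof}

\subsection{Reduction to quadratic numbers}

\begin{prop} \label{prop rank one}
Let $D$ be large enough. Let $\alpha$ be a non-torsion element of a Galois field $L$ of degree at most $D$, and assume that $h(\alpha)\leq D^{-1/2}$. Put
\[ w=\#\mu(L),\qquad b=\alpha^w,\qquad M=\Q(b,\mu_w),\qquad f=[M:\Q(\mu_w)]. \]
\begin{enumerate}
\item The number $b$ is rational, or its minimal polynomial over $\Z$ has the form $aX^2+tX+a$ with $a\geq1$. In particular, $M/\Q$ is abelian.
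\item There is a divisor $s$ of $w$ such that $\beta=\alpha^{w/s}$ belongs to $M$ and
\begin{equation} \label{eq degree}
fw\varphi(w)\leq sD.
\end{equation}
\item As $D\to+\infty$, we have, uniformly in $L$ and $\alpha$,
\begin{equation} \label{eq key}
f\,h(b)h(\beta)\leq(e^\gamma+o(1))\,h(\alpha)^2D\log\log D.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
(1) Suppose that two conjugates of $\alpha$ are multiplicatively independent. Theorem \ref{thm product} with $n=2$ then gives $h(\alpha)^2\gg(D\log\log16D)^{-2/3}$. For large $D$, this contradicts $h(\alpha)^2\leq1/D$.

Thus $\Gal(L/\Q)$ preserves the line spanned by $\alpha$ in $L^\times\otimes_\Z\Q$. It acts on this line through a finite subgroup of $\Q^\times$, that is, by $\pm1$. Every conjugate of $\alpha$ is therefore of the form $\zeta\alpha^{\pm1}$ with $\zeta\in\mu(L)$, and every conjugate of $b$ is $b$ or $b^{-1}$. This proves (1).

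(2) Put $m=[M(\alpha):M]$. By Lemma \ref{lmm Kummer}, $s=w/m$ is an integer and $\alpha^m\in M$. The subfield $M(\alpha)$ of $L$ has degree $fm\varphi(w)$, which gives \eqref{eq degree}.

(3) By \eqref{eq degree}, we have
\[ f\,h(b)h(\beta)=\frac{fw^2}{s}h(\alpha)^2\leq\frac{w}{\varphi(w)}Dh(\alpha)^2. \]
It remains to apply \eqref{eq w}.
\end{proof}

\subsection{End of the proof}
We assume throughout that $D$ is large enough.

\begin{proof}[Proof of Theorem \ref{thm exact}(1)]
Put $W=W_8(D)$. Let $\alpha$ be a non-torsion element of a Galois field of degree at most $D$ with $h(\alpha)\leq(\log2)/(2W)$. By Lemma \ref{lmm examples}, it suffices to prove that $\alpha$ is a root of one of the four polynomials in the statement.

By \eqref{eq W}, we have $h(\alpha)\leq D^{-1/2}$, so Proposition \ref{prop rank one} applies. We keep its notation. Combining \eqref{eq W} and \eqref{eq key}, we obtain
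\begin{equation} \label{eq numeric}
f\,h(b)h(\beta)\leq\frac{(\log2)^2}{8}+o(1)<0.061.
\end{equation}
Theorem \ref{thm abelian}(1) gives $h(\beta)>0.134$, and therefore $h(b)<0.456$.

A non-torsion rational number has height at least $\log2$, so $b$ is quadratic. Its minimal polynomial $aX^2+tX+a$ has Mahler measure $e^{2h(b)}<2.5$, which forces $a\leq2$. If $a=1$, then $\vert t\vert\geq3$ because $b$ is non-torsion, and the Mahler measure is at least $\theta^2>2.6$. Hence $a=2$, and $t$ is odd because the polynomial is primitive. If $\vert t\vert\geq5$, the Mahler measure is at least $4$. We conclude that
\[ 2b^2+tb+2=0 \quad\text{with}\quad t\in\{\pm1,\pm3\}. \]
In particular, $h(b)=(\log2)/2$ and $h(\alpha)=(\log2)/(2w)$. Thus $w\geq W$, and it remains to prove that $w\leq W$.

Since $\beta^s=b$, we have
\[ s=\frac{h(b)}{h(\beta)}\leq\frac{6\log2}{\log5}<3. \]
On the other hand, \eqref{eq numeric} reads $f(\log2)^2/(4s)<0.061$, which implies $s>f$. Hence $s=2$ and $f=1$. Inequality \eqref{eq degree} becomes $w\varphi(w)\leq2D$.

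As $f=1$, the square root $\beta$ of $b$ lies in $\Q(\mu_w)$. We have $(\beta+\beta^{-1})^2=(4-t)/2$, so $\Q(\mu_w)$ contains one of $\sqrt2,\sqrt6,\sqrt{10},\sqrt{14}$. The corresponding quadratic fields have conductors $8,24,40,56$, and so $8$ divides $w$. The definition of $W_8(D)$ now gives $w\leq W$. Therefore $w=W$ and $2\alpha^{2W}+t\alpha^W+2=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm exact}(2)]
Put $W=W_1(D)$. Let $\alpha$ be a non-torsion algebraic integer in a Galois field of degree at most $D$ with $h(\alpha)\leq(\log\theta)/W$. By Lemma \ref{lmm examples}, it suffices to prove that equality holds.

Proposition \ref{prop rank one} applies again. This time, \eqref{eq W} and \eqref{eq key} give
\[ h(b)h(\beta)\leq\frac{(\log\theta)^2}{2}+o(1). \]
Since $\beta$ is an algebraic integer, Theorem \ref{thm abelian}(2) gives $h(\beta)\geq(\log\theta)/2$. Hence $h(b)\leq\log\theta+o(1)<1/2$.

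Thus $b$ is not rational. As it is an algebraic integer, its minimal polynomial is $X^2+tX+1$, with Mahler measure less than $e$. We have $\vert t\vert\geq3$ because $b$ is non-torsion, and $\vert t\vert\geq4$ would give a Mahler measure at least $2+\sqrt3>e$. So $\vert t\vert=3$ and $h(b)=\log\theta$.

It follows that $s=h(b)/h(\beta)\leq2$. By \eqref{eq degree}, we get $w\varphi(w)\leq2D$, and so $w\leq W$. We conclude that $h(\alpha)=(\log\theta)/w\geq(\log\theta)/W$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD99} F. Amoroso and S. David, \textit{Le probl\`eme de Lehmer en dimension sup\'erieure}, J. Reine Angew. Math. \textbf{513} (1999), 145--179.

\bibitem{AD00} F. Amoroso and R. Dvornicich, \textit{A lower bound for the height in abelian extensions}, J. Number Theory \textbf{80} (2000), 260--272.

\bibitem{AM16} F. Amoroso and D. Masser, \textit{Lower bounds for the height in Galois extensions}, Bull. Lond. Math. Soc. \textbf{48} (2016), 1008--1012.

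\bibitem{AV12} F. Amoroso and E. Viada, \textit{Small points on rational subvarieties of tori}, Comment. Math. Helv. \textbf{87} (2012), 355--383.

\bibitem{BG06} E. Bombieri and W. Gubler, \textit{Heights in Diophantine Geometry}, New Mathematical Monographs 4, Cambridge University Press, 2006.

\bibitem{D79} E. Dobrowolski, \textit{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. \textbf{34} (1979), 391--401.

\bibitem{HW} G. H. Hardy and E. M. Wright, \textit{An Introduction to the Theory of Numbers}, sixth edition, Oxford University Press, 2008.

\bibitem{O26} M. Okazaki, \textit{The Northcott number of $\Q^{\mathrm{ab}}\setminus\mu$}, preprint, arXiv:2612.16317.

\bibitem{S73} A. Schinzel, \textit{On the product of the conjugates outside the unit circle of an algebraic number}, Acta Arith. \textbf{24} (1973), 385--399.

\bibitem{S77} A. Schinzel, \textit{Abelian binomials, power residues and exponential congruences}, Acta Arith. \textbf{32} (1977), 245--274.

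\end{thebibliography}

\end{document}
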